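\documentclass[12pt]{amsart}
\usepackage[margin=1.15in]{geometry}
\usepackage{amsmath,amssymb,mathtools}
\usepackage[shortlabels]{enumitem}
\usepackage[colorlinks=true]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}
\newtheorem{remark}[theorem]{Remark}

\DeclareMathOperator{\Crit}{Crit}
\DeclareMathOperator{\Bs}{Bs}
\DeclareMathOperator{\dlog}{dlog}
\def\bA{\mathbb A}
\def\bP{\mathbb P}
\def\Z{\mathbb Z}
\def\Q{\mathbb Q}
\def\R{\mathbb R}
\def\C{\mathbb C}
\def\F{\mathbb F}
\def\lk{\bar\kappa}

\title{Contractible hypersurfaces of log general type}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For every $n\geq 4$ we write down smooth hypersurfaces in $\C^{n+1}$ that are diffeomorphic to $\R^{2n}$ and of log general type. This answers a question of Zaidenberg \cite{Z1,Z2}. We also disprove his isotriviality conjecture in three or more variables, and we realize every logarithmic Kodaira dimension, including zero, by a contractible hypersurface.
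\end{abstract}

\maketitle

\section{Introduction}

A basic problem of affine algebraic geometry is to find out how much the topology of a hypersurface says about its equation. In two variables it says a great deal. By theorems of Abhyankar--Moh, Suzuki and Lin--Zaidenberg \cite{AM,Su,LZ}, an irreducible contractible curve in $\bA^2$ is, in suitable coordinates, a line or a cuspidal curve $x^k=y^l$.

In higher dimensions there are many smooth contractible hypersurfaces other than affine space \cite{tDP,tD,K1,CD,KR}; see \cite{Z1} for a survey. None of these examples is of log general type. Contractible varieties of log general type do exist, the first one being Ramanujam's surface \cite{R}, but none was known to be a hypersurface \cite[after 2.5]{Z1}.

Zaidenberg therefore asked whether a smooth contractible hypersurface can be of log general type \cite{Z2}. In the same place he stated the \emph{isotriviality conjecture}: if a reduced, irreducible hypersurface $\{F=0\}\subset\bA^N$ is contractible, then the general fibers of $F$ are pairwise isomorphic. For $N=2$ this follows from the classification just recalled.

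The following theorem answers the question and refutes the conjecture.

\begin{theorem}\label{thm:main}
For every $n\geq 4$ there is a polynomial $F\colon\bA^{n+1}\to\bA^1$ such that, for all but two values of $c\in\C$,
\begin{enumerate}[(i)]
\item the fiber $F^{-1}(c)$ is smooth and diffeomorphic to $\R^{2n}$,\label{item:main:1}
\item it is of log general type,\label{item:main:2}
\item it is isomorphic to only finitely many other fibers of $F$.\label{item:main:3}
\end{enumerate}
\end{theorem}

\begin{remark}
For $n=4$ one can take
$$
F(t,u,v,z_1,z_2)=p_1^2p_2^2(1-p_1-p_2)-t,
$$
where
$$
p_1=z_1(1+tv)^3+tuz_2^2\qquad\text{and}\qquad p_2=z_2(1+tv)^2+t^2u^2z_1^3 .
$$
The two excluded values are $0$ and $16/3125$. In each dimension $n\geq4$, our hypersurfaces have arbitrarily many moduli, see Corollary \ref{cor:moduli}. We do not know whether examples of log general type exist for $n=2$ or $n=3$.

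The proof starts from a polynomial map $p\colon\bA^n\to\bA^{n-2}$ that has a linear section and whose general fiber is an acyclic surface of log general type. Over a divisor in $\bA^{n-2}$, we replace each fiber by its tangent plane at the section. Homology does not notice the change, so the result is again contractible. Logarithmic pluricanonical forms do notice it, since they may now have poles along the divisor. Because the section is linear, the result is cut out by one equation.
\end{remark}

By a theorem of Fujita \cite{F}, no smooth contractible surface has logarithmic Kodaira dimension $\lk=0$. We know of no earlier contractible variety with $\lk=0$ in any positive dimension. It turns out that this gap closes in dimension three.

\begin{theorem}\label{thm:geography}
Let $n\geq 3$ and $0\leq k\leq n$, with $(n,k)\neq(3,3)$. Then there is a smooth hypersurface $X\subset\bA^{n+1}$ that is diffeomorphic to $\R^{2n}$ and has $\lk(X)=k$.
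\end{theorem}

Finally, the isotriviality conjecture fails as soon as the number of variables exceeds two.

\begin{theorem}\label{thm:isotrivial}
For every $N\geq 3$ there is a polynomial on $\bA^N$ whose zero fiber is smooth and contractible, while each of its other fibers is isomorphic to only finitely many fibers.
\end{theorem}

\subsection*{Outline of the paper}
Varieties are irreducible and defined over $\C$. We use throughout the theorem of Dimca and Ramanujam, a consequence of the h-cobordism theorem: a smooth contractible affine variety of dimension $n\geq3$ is diffeomorphic to $\R^{2n}$, see \cite[1.3]{Z1}.

Section \ref{sec:modifications} describes the effect of an affine modification on topology and on logarithmic forms. Section \ref{sec:map} introduces the map $p$. Theorem \ref{thm:main} is proved in Section \ref{sec:main}, and Theorems \ref{thm:geography} and \ref{thm:isotrivial} in Section \ref{sec:applications}.

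\section{Modifications that preserve contractibility}\label{sec:modifications}

\subsection{Logarithmic forms}

\begin{defn}
Let $X$ be a smooth variety, and let $\overline X$ be a smooth compactification whose boundary $\Delta$ is a simple normal crossing divisor. An $m$-canonical form on $X$ is \emph{logarithmic} if it extends to a section of $m(K_{\overline X}+\Delta)$. This does not depend on $\overline X$. The \emph{logarithmic Kodaira dimension} $\lk(X)$ is the Iitaka dimension of $K_{\overline X}+\Delta$, and $X$ is of \emph{log general type} if $\lk(X)=\dim X$.

We write $\Bs(X)\subset X$ for the common zero set of all logarithmic $m$-canonical forms, $m\geq1$. It is preserved by isomorphisms, and it is a proper closed subset if $\lk(X)\geq0$.
\end{defn}

We need the following results of Iitaka, see \cite[Chapter 11]{I1} and \cite{I2}.
\begin{enumerate}[label=(L\arabic*),ref=(L\arabic*)]
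\item Logarithmic forms pull back to logarithmic forms under dominant, generically finite morphisms. In particular, $\lk(X^\circ)\geq\lk(X)$ for a dense open subset $X^\circ\subset X$. If $f_1,\dots,f_n$ are units on $X$ and $n=\dim X$, then $\dlog f_1\wedge\dots\wedge\dlog f_n$ is logarithmic.\label{L1}
\item A form is logarithmic if and only if its pull-back to a finite \'etale cover is, and such covers preserve $\lk$. Exterior products of logarithmic forms are logarithmic, and $\lk(X\times Y)=\lk(X)+\lk(Y)$.\label{L2}
\item If $X$ is a closed subvariety of a torus $(\C^*)^N$ and $\Gamma\subset(\C^*)^N$ is its stabilizer, then $\lk(X)=\dim X-\dim\Gamma$.\label{L3}
\end{enumerate}

\begin{lemma}\label{lem:extend}
Let $X^\circ$ be a dense open subset of a smooth variety $X$, and let $\eta$ be a logarithmic $m$-canonical form on $X^\circ$. Then $\eta$ has a pole of order at most $m$ along each prime divisor of $X$. If $\eta$ is regular on $X$, then it is logarithmic on $X$.
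\end{lemma}

\begin{proof}
Choose $\overline X$ as above, and take a log resolution of $\overline X\setminus X^\circ$ that is an isomorphism over $X^\circ$. On this resolution, $\eta$ has poles of order at most $m$. The order of $\eta$ along a prime divisor of $\overline X$ equals its order along the strict transform. Both claims follow.
\end{proof}

\begin{lemma}\label{lem:one-form}
Let $f\neq0$ be a regular function on a smooth variety $X$ and put $X^\circ\coloneqq\{f\neq0\}$. Suppose that some nonzero logarithmic pluricanonical form $\Omega$ on $X^\circ$ is regular on $X$ and divisible there by $f$. Then $\lk(X)=\lk(X^\circ)$.
\end{lemma}

\begin{proof}
Let $\eta_0,\dots,\eta_s$ be logarithmic $m$-canonical forms on $X^\circ$. For large $N$, the forms $\eta_i\Omega^N$ are regular on $X$, hence logarithmic on $X$ by Lemma \ref{lem:extend}. They have the same ratios as the $\eta_i$. Thus $\lk(X)\geq\lk(X^\circ)$, and the other inequality is in \ref{L1}.
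\end{proof}

\subsection{Replacing a divisor}

Let $\pi\colon X\to M$ be a morphism of smooth varieties, let $G$ be a regular function on $M$, and put $t\coloneqq G\circ\pi$. We assume that the schemes
$$
H\coloneqq\{G=0\}\subset M\qquad\text{and}\qquad E\coloneqq\{t=0\}\subset X
$$
are nonempty smooth divisors, and that $\pi$ induces an isomorphism $X\setminus E\cong M\setminus H$.

The first item below is a version of results of Kaliman \cite[Theorem 3.5]{K2} and Kaliman--Zaidenberg \cite[Section 3]{KZ}. We include the short proof.

\begin{proposition}\label{prop:modification}
Under these assumptions, we have the following.
\begin{enumerate}[(i)]
\item If $M$ is contractible and $E\to H$ induces an isomorphism on integral homology, then $X$ is contractible.\label{item:mod:1}
\item Suppose that the Jacobian determinant of $\pi$ is divisible by $t^k$, where $k\geq1$. Then $X$ and $X\setminus E$ have the same logarithmic $m$-canonical forms, and on $X$ each of them is divisible by $t^{(k-1)m}$. In particular $\lk(X)=\lk(X\setminus E)$, and $E\subset\Bs(X)$ if $k\geq2$.\label{item:mod:2}
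\end{enumerate}
The hypothesis of \ref{item:mod:2} holds with $k=1$ whenever $\dim\pi(E)<\dim E$.
\end{proposition}

\begin{proof}
Since $t=G\circ\pi$, the map $\pi$ is transverse to $H$. The Thom isomorphisms therefore identify $H_i(X,X\setminus E)\to H_i(M,M\setminus H)$ with $H_{i-2}(E)\to H_{i-2}(H)$. In the situation of \ref{item:mod:1}, the five lemma then shows that $X$ is acyclic.

As $M$ is simply connected, $\pi_1(M\setminus H)$ is normally generated by the meridians of the components of $H$. Each component of $H$ receives a component of $E$, and a small disc transverse to $E$ maps to a disc transverse to $H$. Hence all these meridians are trivial in $\pi_1(X)$. Since $\pi_1(X\setminus E)\to\pi_1(X)$ is onto, $X$ is simply connected. Item \ref{item:mod:1} now follows from the theorems of Hurewicz and Whitehead.

For \ref{item:mod:2}, let $\eta$ be a logarithmic $m$-canonical form on $M\setminus H$. By Lemma \ref{lem:extend}, $G^m\eta$ is regular on $M$. Its pull-back $t^m\pi^*\eta$ is then divisible by $t^{km}$. So $\pi^*\eta$ is regular on $X$ and divisible by $t^{(k-1)m}$, and it is logarithmic on $X$ by Lemma \ref{lem:extend}. Conversely, logarithmic forms on $X$ restrict to logarithmic forms on $X\setminus E$ by \ref{L1}.

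If $\dim\pi(E)<\dim E$, then the Jacobian determinant vanishes along the reduced divisor $E$. This gives the last assertion.
\end{proof}

\section{A polynomial map with acyclic general fibers}\label{sec:map}

On $\bA^4$, with coordinates $x,y,z_1,z_2$, consider the monomials
$$
m_1\coloneqq z_1y^3,\qquad m_2\coloneqq xz_2^2,\qquad m_3\coloneqq z_2y^2,\qquad m_4\coloneqq x^2z_1^3 .
$$
They form a basis of the character lattice of $(\C^*)^4$, because
\begin{equation}\label{eq:basis}
y=\frac{m_1^3m_2^2}{m_3^4m_4},\qquad z_1=\frac{m_1}{y^3},\qquad z_2=\frac{m_3}{y^2},\qquad x=\frac{m_2}{z_2^2}.
\end{equation}
Put
$$
p_1\coloneqq m_1+m_2,\qquad p_2\coloneqq m_3+m_4,\qquad S\coloneqq\{p_1=p_2=1\}\subset\bA^4 .
$$
On the plane $\{x=0,\ y=1\}$ we have $(p_1,p_2)=(z_1,z_2)$, so this plane is a section of $(p_1,p_2)\colon\bA^4\to\bA^2$.

The surface $S$ is of a known kind. It arises from three horizontal and three vertical lines on $\bP^1\times\bP^1$ by the method of cutting cycles, cf.~\cite{MS,tDP2}. What we need is the presentation above, with total space $\bA^4$ and a linear section.

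\begin{proposition}\label{prop:S}
The surface $S$ is smooth, irreducible and $\Z$-acyclic. Over $(\C^*)^2$, the map $(p_1,p_2)$ is isomorphic to the projection $S\times(\C^*)^2\to(\C^*)^2$.
\end{proposition}

\begin{proof}
By \eqref{eq:basis}, the subgroup $\{m_1=m_2,\ m_3=m_4\}$ of $(\C^*)^4$ is identified with $(\C^*)^2$ by $(m_1,m_3)$. It acts on $\bA^4$, and $(p_1,p_2)$ is equivariant for this action. This gives the trivialization. In particular $S\times(\C^*)^2$ is isomorphic to an open subscheme of $\bA^4$, so $S$ is a smooth irreducible surface.

Let $L\coloneqq\bA^1\setminus\{0,1\}$ and $S^\circ\coloneqq S\cap(\C^*)^4$. By \eqref{eq:basis}, the map $(m_1,m_3)$ is an isomorphism $S^\circ\cong L\times L$. Hence $H^2(S^\circ,\Z)\cong\Z^4$, and the classes of the units $m_1,\dots,m_4$ form a basis of $H^1(S^\circ,\Z)$.

Let $w$ be one of the four coordinates and put $C_w\coloneqq S\cap\{w=0\}$. Exactly one of $m_1,m_2$ and exactly one of $m_3,m_4$ is divisible by $w$. The two remaining monomials together involve all three other coordinates, and $C_w$ is defined by setting them equal to $1$. As they are part of a basis, the scheme $C_w$ is isomorphic to $\C^*$. The four curves $C_w$ are disjoint, and their union is $S\setminus S^\circ$.

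Consider the Gysin sequence with integer coefficients
\begin{multline*}
0\to H^1(S)\to H^1(S^\circ)\xrightarrow{\ r_1\ }\bigoplus_w H^0(C_w)\to H^2(S)\\
\to H^2(S^\circ)\xrightarrow{\ r_2\ }\bigoplus_w H^1(C_w)\to H^3(S).
\end{multline*}
The map $r_1$ records the orders of vanishing of the $m_i$. Its matrix is the matrix of exponents, so $r_1$ is an isomorphism. Since $S$ is an affine surface, $H^i(S)=0$ for $i\geq3$. Thus $r_2\colon\Z^4\to\Z^4$ is surjective, hence bijective. It follows that $H^1(S)=H^2(S)=0$.
\end{proof}

\section{Proof of Theorem \ref{thm:main}}\label{sec:main}

\subsection{The hypersurfaces}

Fix $n\geq4$ and put $\ell\coloneqq n-2$. Give $\bA^n$ the coordinates $x,y$ and $z=(z_1,\dots,z_\ell)$, set $p_i\coloneqq z_i$ for $i\geq3$, and let
$$
p\coloneqq(p_1,\dots,p_\ell)\colon\bA^n\longrightarrow\bA^\ell .
$$
Then $p(0,1,z)=z$. We denote the coordinates on the target by $b_1,\dots,b_\ell$.

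\begin{defn}
A nonconstant polynomial $g\in\C[b_1,\dots,b_\ell]$ is \emph{admissible} if $g-g(0)$ is divisible by $(b_1\cdots b_\ell)^2$ and $0$ is not a critical value of $g$. Its \emph{rank} $\rho(g)$ is the dimension of the subspace of $\Q^\ell$ spanned by the exponents of its monomials.
\end{defn}

An admissible $g$ has a critical point at the origin, so $g(0)\neq0$. Hence $D\coloneqq\{g=0\}$ is a smooth hypersurface in $\bA^\ell$ that is contained in $(\C^*)^\ell$. We define
\begin{equation}\label{eq:X}
X_g\coloneqq\bigl\{\,t=g\bigl(p(tu,1+tv,z)\bigr)\bigr\}\subset\bA^{n+1}_{t,u,v,z}.
\end{equation}
The substitution used here is a fiberwise form of tom Dieck's hyperbolic modification \cite{tD}.

\begin{proposition}\label{prop:contractible}
If $g$ is admissible, then $X_g$ is smooth and contractible. The divisor $E\coloneqq\{t=0\}\subset X_g$ is smooth and contained in $\Bs(X_g)$.
\end{proposition}

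\begin{proof}
Put $G\coloneqq g\circ p$ and $H\coloneqq\{G=0\}\subset\bA^n$, and consider
$$
\pi\colon X_g\longrightarrow\bA^n,\qquad(t,u,v,z)\longmapsto(tu,1+tv,z).
$$
Equation \eqref{eq:X} says that $t=G\circ\pi$. The restriction $X_g\setminus E\to\bA^n\setminus H$ is an isomorphism, with inverse $t=G$, $u=x/G$, $v=(y-1)/G$. Since $p(0,1,z)=z$, we have $E=\bA^2_{u,v}\times D$ as schemes. Thus $E$ is a smooth Cartier divisor, and $X_g$ is smooth and irreducible.

Since $D\subset(\C^*)^\ell$, Proposition \ref{prop:S} gives $H=p^{-1}(D)\cong S\times D$. So $H$ is smooth and $p\colon H\to D$ induces an isomorphism on homology. The composite $E\to H\to D$ is the projection $\bA^2\times D\to D$. Therefore $E\to H$ induces an isomorphism on homology, and $X_g$ is contractible by Proposition \ref{prop:modification}\ref{item:mod:1}.

At a given point of $E$, choose $i$ with $\partial_ig(z)\neq0$, and let $z'$ be obtained from $z$ by omitting $z_i$. Then $(t,u,v,z')$ are local coordinates on $X_g$, and $(G,x,y,z')$ are local coordinates on $\bA^n$. In these coordinates $\pi$ is given by $(t,tu,1+tv,z')$. Hence
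\begin{equation}\label{eq:jacobian}
\sigma\coloneqq\pi^*(dx\wedge dy\wedge dz_1\wedge\dots\wedge dz_\ell)\quad\text{is divisible by }t^2 .
\end{equation}
Proposition \ref{prop:modification}\ref{item:mod:2}, with $k=2$, gives $E\subset\Bs(X_g)$.
\end{proof}

\subsection{The logarithmic Kodaira dimension}

From now on we regard $x$, $y$, $m_i$ and $p_i$ as functions on $X_g$, by means of $\pi$.

\begin{proposition}\label{prop:kappa}
If $g$ is admissible, then $\lk(X_g)=2+\rho(g)$.
\end{proposition}

\begin{proof}
Let $f\coloneqq txyz_1z_2\,p_1\cdots p_\ell$ and $X^\circ\coloneqq\{f\neq0\}\subset X_g$. By Lemma \ref{lem:one-form}, the two steps below prove the proposition.

\medskip

\textbf{Step 1.} We have $\lk(X^\circ)=2+\rho(g)$.

\smallskip

Put $\xi_1\coloneqq m_1/p_1$ and $\xi_2\coloneqq m_3/p_2$, so that $1-\xi_1=m_2/p_1$ and $1-\xi_2=m_4/p_2$. By \eqref{eq:basis}, the map $(\xi_1,\xi_2,p)$ is an isomorphism
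$$
X^\circ\cong L\times L\times\bigl((\C^*)^\ell\setminus D\bigr),
$$
where $L=\bA^1\setminus\{0,1\}$ has $\lk(L)=1$. The last factor is the graph of $g$, which is closed in $(\C^*)^\ell\times\C^*$. Its stabilizer consists of the pairs $(\lambda,\mu)$ with $g(\lambda b)=\mu g(b)$. As $g(0)\neq0$, this means that $\mu=1$ and that $\lambda^\alpha=1$ for each exponent $\alpha$ of $g$. So the stabilizer has dimension $\ell-\rho(g)$, and Step 1 follows from \ref{L2} and \ref{L3}.

\medskip

\textbf{Step 2.} There is a nonzero logarithmic $2$-canonical form on $X^\circ$ that is regular on $X_g$ and divisible by $f$.

\smallskip

Write $b_1\partial_1g=(b_1\cdots b_\ell)^2h$. Then $h$ is a nonzero polynomial, because $g$ is admissible. Since $t=g(p)$, we have
$$
\beta\coloneqq\dlog t\wedge\dlog p_2\wedge\dots\wedge\dlog p_\ell=\frac{(p_1\cdots p_\ell)^2h(p)}{t}\,\dlog p_1\wedge\dots\wedge\dlog p_\ell .
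$$
By \ref{L1}, the $2$-canonical form
$$
\Omega\coloneqq\bigl(\dlog\xi_1\wedge\dlog\xi_2\wedge\beta\bigr)\cdot\bigl(\dlog(1-\xi_1)\wedge\dlog(1-\xi_2)\wedge\beta\bigr)
$$
is logarithmic on $X^\circ$. To compute it, note that
$$
\dlog m_1\wedge\dlog m_2=\frac{d\xi_1}{\xi_1(1-\xi_1)}\wedge\dlog p_1,
$$
and likewise for $m_3,m_4$. Together with \eqref{eq:basis}, this yields
$$
\frac{d\xi_1\wedge d\xi_2}{\xi_1(1-\xi_1)\xi_2(1-\xi_2)}\wedge\dlog p_1\wedge\dots\wedge\dlog p_\ell=\pm\frac{\sigma}{xyz_1\cdots z_\ell}.
$$
Moreover,
$$
\xi_1(1-\xi_1)\xi_2(1-\xi_2)=\frac{m_1m_2m_3m_4}{p_1^2p_2^2}=\frac{x^3y^5z_1^4z_2^3}{p_1^2p_2^2}.
$$
Using $p_i=z_i$ for $i\geq3$, we obtain
\begin{align*}
\Omega&=\frac{x^3y^5z_1^4z_2^3}{p_1^2p_2^2}\cdot\frac{(p_1\cdots p_\ell)^4h(p)^2}{t^2}\cdot\frac{\sigma^2}{(xyz_1\cdots z_\ell)^2}\\
&=xy^3z_1^2z_2\,(p_1\cdots p_\ell)^2\,h(p)^2\,(\sigma/t)^2 .
\end{align*}
By \eqref{eq:jacobian}, the form $\sigma/t$ is regular on $X_g$ and divisible by $t$. So $\Omega$ has the required properties.
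\end{proof}

\subsection{Telling the hypersurfaces apart}

We write $\Crit(g)\subset\C$ for the finite set of critical values of a regular function $g$.

\begin{proposition}\label{prop:finite}
Fix a variety $X$. As $g$ runs over the admissible polynomials with $X_g\cong X$, the set $\Crit(g)$ takes only finitely many values up to multiplication by elements of $\C^*$.
\end{proposition}

\begin{proof}
We first check that $\Crit(t|_{X_g})=\Crit(g)$. Over $\{b_1b_2\neq0\}$, the map $p$ is a submersion, and every point of $\{b_1b_2=0\}$ is critical for $g$. As $p$ is surjective, $G=g\circ p$ has the same critical values as $g$, and $0$ is not among them. The function $t$ has no critical points on $E$, and away from $E$ it is identified with $G$. This proves the claim.

Now choose an isomorphism $X_g\cong X$. By Proposition \ref{prop:kappa}, $\Bs(X)$ is a proper closed subset of $X$. By Proposition \ref{prop:contractible}, the divisor of $t$ is reduced and contained in $\Bs(X)$. This leaves finitely many possibilities for that divisor. Since $X$ is simply connected, its units are constant, so the divisor determines $t$ up to a scalar.
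\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let
\begin{equation}\label{eq:g0}
g_0\coloneqq(b_1\cdots b_\ell)^2(1-b_1-\dots-b_\ell)\qquad\text{and}\qquad F\coloneqq g_0\bigl(p(tu,1+tv,z)\bigr)-t .
\end{equation}
The only critical point of $g_0$ outside its zero set is given by $b_1=\dots=b_\ell=2/(2\ell+1)$. Thus $\Crit(g_0)$ consists of the two values $0$ and $2^{2\ell}/(2\ell+1)^{2\ell+1}$.

For $c\notin\Crit(g_0)$, the polynomial $g_0-c$ is admissible of rank $\ell=n-2$, and $F^{-1}(c)=X_{g_0-c}$. Items \ref{item:main:1} and \ref{item:main:2} follow from Propositions \ref{prop:contractible} and \ref{prop:kappa} and the Dimca--Ramanujam theorem.

If $\Crit(g_0-c')=\lambda\cdot\Crit(g_0-c)$, then the affine map $w\mapsto\lambda(w-c)+c'$ permutes the two points of $\Crit(g_0)$ and sends $c$ to $c'$. Only two affine maps permute these points, so $c$ leaves at most two possibilities for $c'$. Item \ref{item:main:3} now follows from Proposition \ref{prop:finite}.
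\end{proof}

\begin{corollary}\label{cor:moduli}
Let $n\geq4$ and $N\geq1$. There is a family of smooth contractible hypersurfaces of log general type in $\bA^{n+1}$, parametrized by a dense open subset of $\bA^N$, in which each isomorphism class occurs only finitely often.
\end{corollary}

\begin{proof}
For $a\in\bA^N$, put $Q_a(w)\coloneqq w^{N+2}+a_Nw^N+\dots+a_1w+1$, and let $g_a\coloneqq Q_a\circ g_0$, with $g_0$ as in \eqref{eq:g0}. If $a$ is general, then $Q_a$ has simple roots, none of them in $\Crit(g_0)$, and $a_1\neq0$. In this case $g_a$ is admissible. It has rank $\ell$, because every monomial of $g_0$ occurs in it.

Since $g_0$ is surjective, $\Crit(Q_a)\subset\Crit(g_a)$. By Proposition \ref{prop:finite}, it is enough to show that, for a given finite set $\Sigma\subset\C$, only finitely many $a$ satisfy $\mu^{N+2}\Crit(Q_a)=\Sigma$ for some $\mu\in\C^*$.

Consider the monic polynomials of degree $N+2$ with no term $w^{N+1}$. The map that sends such a polynomial to its unordered tuple of critical values is finite. Indeed, it is weighted homogeneous, and $w^{N+2}$ is the only one whose critical values all vanish. Hence there are finitely many possibilities for $\mu^{N+2}Q_a(w/\mu)$. The constant term of this polynomial is $\mu^{N+2}$, so there are finitely many possibilities for $\mu$ and for $a$.
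\end{proof}

\section{Other Kodaira dimensions and the isotriviality conjecture}\label{sec:applications}

The examples in this section are built from the polynomial
$$
P(t,u,v)\coloneqq\frac{(1+tu)^2-(1+tv)^3}{t}.
$$
By tom Dieck and Petrie \cite{tDP}, see also \cite[1.7]{Z1}, the surface $T\coloneqq\{P=1\}\subset\bA^3$ is smooth and contractible, and $\lk(T)=1$. Note that $P(0,u,v)=2u-3v$ and $P(\lambda^{-1}t,\lambda u,\lambda v)=\lambda P(t,u,v)$.

\subsection{Two threefolds}

The next proof uses an automorphism $\gamma$ of order six such that $\gamma^*-1$ is invertible on reduced cohomology, so that its mapping torus is a homology circle. The same criterion is applied to Milnor fibers in \cite[Section 2.2]{CKSW}.

\begin{proposition}\label{prop:threefolds}
For $d\geq1$, the hypersurface
$$
Y_d\coloneqq\{P(t,u,v)=z^d-1\}\subset\bA^4
$$
is smooth and contractible. Moreover, $\lk(Y_6)=0$ and $\lk(Y_{12})=2$.
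\end{proposition}

\begin{proof}
The scheme $E\coloneqq\{t=0\}\subset Y_d$ is isomorphic to $\bA^2$. With $x=1+tu$ and $y=1+tv$, its complement is
$$
Y_d^\circ=\{x^2-y^3=t(z^d-1),\ t\neq0\}.
$$
Let $V_d\coloneqq\{x^2-y^3=z^d-1\}\subset\bA^3$, a smooth surface. The map
\begin{equation}\label{eq:cover}
V_d\times\C^*\longrightarrow Y_d^\circ,\qquad(x,y,z,s)\longmapsto(s^3x,s^2y,z,s^6)
\end{equation}
is finite and \'etale. So $Y_d$ is smooth, and $t\colon Y_d^\circ\to\C^*$ is a fiber bundle with fiber $V_d$. Its monodromy is $\gamma(x,y,z)=(-x,\omega y,z)$, where $\omega$ is a primitive third root of unity.

Let $r$ be a prime. One of the groups $\langle\gamma^2\rangle$ and $\langle\gamma^3\rangle$ has order prime to $r$, and the quotient of $V_d$ by either group is $\bA^2$. Hence $\gamma$ has no nonzero invariants in $\widetilde H^*(V_d,\F_r)$, and $\gamma^*-1$ is invertible there. By the Wang sequence, $t$ induces an isomorphism $H^*(\C^*,\F_r)\cong H^*(Y_d^\circ,\F_r)$. The class of $t$ has residue $1$ along $E$, so the Gysin sequence shows that $Y_d$ is $\F_r$-acyclic. As $r$ is arbitrary, $Y_d$ is $\Z$-acyclic.

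Over $B\coloneqq\{z^d\neq1\}\subset\bA^1$, the homogeneity of $P$ identifies $Y_d$ with $T\times B$. Therefore $\pi_1(Y_d)$ is generated by loops that lie in the section $\{t=v=0\}$. This section is isomorphic to $\bA^1$. So $Y_d$ is simply connected, and hence contractible.

Let $M$ be the hypersurface $\{x^2-y^3=t(z^d-1)\}\subset\bA^4$ with the line $\{x=y=t=0\}$ removed. Both $M$ and its divisor $\{t=0\}$ are smooth, and $Y_d\to M$ maps $E$ onto a curve. Proposition \ref{prop:modification}\ref{item:mod:2}, together with \eqref{eq:cover} and \ref{L2}, gives
$$
\lk(Y_d)=\lk(Y_d^\circ)=\lk(V_d).
$$

The closure $\{x^2-y^3=z^6-w^6\}\subset\bP(3,2,1,1)$ of $V_6$ is a smooth del Pezzo surface of degree one. The curves $\{w=0\}$ and $\{z=0\}$ on it are smooth and anticanonical, and they cross transversally. Hence $V_6$ carries a nonzero logarithmic canonical form $\eta$ and has $\lk(V_6)=0$, while $V_6\setminus\{z=0\}$ is of log general type.

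The double cover $V_{12}\to V_6$ given by $z\mapsto z^2$ is ramified exactly along $\{z=0\}$. So $V_{12}\setminus\{z=0\}$ is of log general type, and the pull-back of $\eta$ is divisible by $z$. Lemma \ref{lem:one-form} gives $\lk(V_{12})=2$.
\end{proof}

\subsection{Raising the dimension and proof of Theorem \ref{thm:geography}}

The following construction is the suspension studied in \cite{KZ}.

\begin{lemma}\label{lem:raise}
Let $X=\{\Phi(t,w)=0\}\subset\bA^1_t\times\bA^n_w$ be smooth and contractible, and suppose that the scheme $X_0\coloneqq X\cap\{t=0\}$ is a smooth contractible divisor. Then
$$
X'\coloneqq\{\Phi(t_1t_2,w)=0\}\subset\bA^{n+2}
$$
has the same properties with respect to the coordinate $t_1$, and $\lk(X')=\lk(X)$.
\end{lemma}

\begin{proof}
We have $X'=\{t=t_1t_2\}\subset X\times\bA^2$. The projection $X'\to X\times\bA^1_{t_1}$ is an isomorphism over $\{t_1\neq0\}$. The divisor $\{t_1=0\}\subset X'$ equals $X_0\times\bA^1$, so $X'$ is smooth. This divisor is contractible, and it is mapped onto $X_0\subset X\times\{0\}$. By Proposition \ref{prop:modification}, $X'$ is contractible and $\lk(X')=\lk(X\times\C^*)=\lk(X)$.
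\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:geography}]
For $3\leq k\leq n$ and $n\geq4$, put $\ell=n-2$ and
$$
g\coloneqq1+(b_1\cdots b_\ell)^2(b_1+\dots+b_{k-2}).
$$
Since $g-1$ is homogeneous, $g$ is admissible. Its rank is $k-2$, so $X_g$ is contractible with $\lk(X_g)=k$ by Propositions \ref{prop:contractible} and \ref{prop:kappa}.

For $k=0,1,2$, start with $Y_6$, $T$ and $Y_{12}$, respectively. In each case the divisor $\{t=0\}$ is an affine space. Repeated use of Lemma \ref{lem:raise} gives contractible hypersurfaces with $\lk=k$ in every dimension $n\geq3$. The Dimca--Ramanujam theorem completes the proof.
\end{proof}

\subsection{The isotriviality conjecture in three variables}

Consider the polynomial
$$
R(t,u,v)\coloneqq\frac{\bigl(1+\tfrac12t+t^2u\bigr)^2-(1+t^2v)^3-t}{t^2}
$$
and its fibers $S_c\coloneqq R^{-1}(c)$. The zero fiber is one of the contractible surfaces that Kaliman and Makar-Limanov embedded in $\bA^3$, see \cite[1.7]{Z1}. Our concern is with the other fibers.

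\begin{proof}[Proof of Theorem \ref{thm:isotrivial}]
The scheme $E_c\coloneqq S_c\cap\{t=0\}$ is the line $2u-3v=c-\tfrac14$. With $x=1+\tfrac12t+t^2u$ and $y=1+t^2v$, we have
$$
S_c\setminus E_c=\{x^2-y^3=t+ct^2,\ t\neq0\}.
$$
Hence every $S_c$ is smooth and irreducible. Proposition \ref{prop:modification}\ref{item:mod:1}, applied to the map $S_0\to T$ given by $(t,u,v)\mapsto(t,\tfrac12+tu,tv)$, shows that $S_0$ is contractible. From now on, $c$ and $c'$ are nonzero.

\medskip

\textbf{Step 1.} We have $\lk(S_c)\geq0$ and $E_c\subset\Bs(S_c)$.

\smallskip

The form $\eta\coloneqq t^{-5}(dy\wedge dt/x)^6$ is regular on $S_c\setminus E_c$. Over $\{t(1+ct)\neq0\}$, pass to the \'etale cover $w^6=t+ct^2$ and write $x=w^3x'$, $y=w^2y'$. This cover is a product of two curves, one of which is $\{x'^2-y'^3=1\}$. On it,
$$
\eta=\Bigl(\frac{dy'}{x'}\wedge\dlog t\Bigr)^5\cdot\Bigl(\frac{dy'}{x'}\wedge\dlog\frac{t}{1+ct}\Bigr),
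$$
and $dy'/x'$ extends holomorphically to the completed elliptic curve. By \ref{L2} and Lemma \ref{lem:extend}, $\eta$ is logarithmic on $S_c\setminus E_c$.

Let $M$ be the surface $\{x^2-y^3=t+ct^2\}\subset\bA^3$ with the origin removed. Near $E_c$, the map $S_c\to M$ is given in local coordinates by $(t,v)\mapsto(t,1+t^2v)$. Step 1 therefore follows from Proposition \ref{prop:modification}\ref{item:mod:2} with $k=2$.

\medskip

\textbf{Step 2.} If an isomorphism $\varphi\colon S_c\to S_{c'}$ maps $E_c$ onto $E_{c'}$, then $c=c'$.

\smallskip

The map $t\colon S_c\to\bA^1$ is surjective, and its general fiber is an elliptic curve with one puncture. So all units on $S_c$ are constant, and $\varphi^*t=\lambda t$ for some $\lambda\in\C^*$. The only singular fiber of $t$ on $S_c$ lies over $-1/c$, which forces $c=\lambda c'$. Hence
$$
\varphi^*(t+c't^2)=\lambda(t+ct^2).
$$
On generic fibers, $\varphi$ is an isomorphism of elliptic curves in short Weierstrass form that preserves the point at infinity. Thus $\varphi^*x=\mu^3x$ and $\varphi^*y=\mu^2y$ for some $\mu\in\C(t)$ with $\mu^6=\lambda$. In particular, $\mu$ is constant. Since $x=y=1$ on both $E_c$ and $E_{c'}$, we get $\mu=1$, and so $c=c'$.

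\medskip

Suppose now that infinitely many $S_{c'}$ are isomorphic to $S_c$. By Step 1, the isomorphisms send the curves $E_{c'}$ to irreducible components of $\Bs(S_c)$. Two of these images must coincide, contrary to Step 2. This proves the theorem for $N=3$.

For $N>3$, view $R$ as a polynomial on $\bA^N$, with fibers $S_c\times\bA^{N-3}$. Since $\lk(S_c)\geq0$, an isomorphism $S_c\times\bA^{N-3}\cong S_{c'}\times\bA^{N-3}$ implies $S_c\cong S_{c'}$, by the cancellation theorem of Iitaka and Fujita \cite{IF}.
\end{proof}

\begin{question}
Is there a smooth contractible hypersurface of log general type in $\bA^3$ or in $\bA^4$?
\end{question}

\end{document}
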